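\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand\PP{{\mathbb P}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\KK{{\mathbb K}}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cC{{\mathcal C}}
\newcommand\cR{{\mathcal R}}
\newcommand\oC{\overline{C}}
\newcommand\ord{\operatorname{ord}}

\begin{document}
\title{Singularities of curves on abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singularities of curves of arbitrary geometric genus $g$ on a complex abelian surface $S$. If $S$ is simple and cannot be defined over $\Qbar$, every such curve is nodal up to an error independent of its degree: its singular points other than nodes have total $\delta$-invariant at most $g^c$, where $c$ is an absolute constant. We then determine when there is no error for the general member of an equigeneric family, as was conjectured by Dedieu and Sernesi for $g\geq 3$. The conjecture holds for $g\geq 4$ on every simple abelian surface. For $g=3$, on a general $(d_1,d_2)$-polarized surface, it fails exactly when $d_1$ is even and $4$ divides $d_2$.
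\end{abstract}

\maketitle

\section{Introduction}
The singularities of an integral curve $\oC$ of geometric genus $g$ on a complex abelian surface have total $\delta$-invariant $\frac12\oC^2+1-g$. Isogenies can raise the self-intersection without changing $g$, so this number is not bounded in terms of the genus. A count of parameters suggests that almost all of it comes from nodes. Indeed, up to translation the curve moves in dimension $g-2$, the surface has three moduli, and each singularity other than a node should cost at least one parameter. The same count suggests that the general member of a maximal family of genus $g$ curves is nodal. This paper examines both expectations, in every genus and every linear system.

Both have their origin in the theory of $K3$ surfaces. Chen \cite{Ch1,Ch2} proved that the rational curves in the primitive linear system of a general $K3$ surface are nodal, and conjectured the same for its multiples. Dedieu and Sernesi \cite[Conj.~(C)]{DS} conjectured that every curve of genus $g\geq1$ on a $K3$ surface, or of genus $g\geq 3$ on an abelian surface, deforms equigenerically to a nodal one. They proved this for the families whose general member has nontrigonal normalization.

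On abelian surfaces, the singularities of \emph{all} curves of a given genus have been determined only for $g=2$. Knutsen and Lelli-Chiesa \cite{KL} showed that on a general $(d_1,d_2)$-polarized surface these curves are all nodal if and only if $4\nmid d_2$, and that otherwise only triple, $4$-tuple and $6$-tuple points can appear besides nodes. In particular, the count of parameters can be wrong. For arbitrary $g$, Dolce and Zucconi \cite{DZ} have recently used o-minimal point counting to bound the singularities of curves in complex abelian varieties polylogarithmically in the degree. Our main result removes the degree altogether, for all but countably many simple abelian surfaces.

\begin{thm}\label{bounded}
There is an absolute constant $c$ with the following property. Let $S$ be a simple complex abelian surface that cannot be defined over $\Qbar$, and let $\oC\subset S$ be an integral curve of geometric genus $g$. Then the sum of the $\delta$-invariants of the singular points of $\oC$ other than nodes is at most $g^c$.
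\end{thm}

Thus, once the nodes are disregarded, only finitely many configurations of topological types of singularities occur in each genus, on all these surfaces and in all their linear systems together. The statement is false without simplicity (cf.~Example \ref{product}). We do not know whether it holds over $\Qbar$, but in each degree the possible exceptions are finite in number:

\begin{cor}\label{finite}
Fix $(d_1,d_2)$. For all but finitely many simple $(d_1,d_2)$-polarized abelian surfaces $(S,L)$, every integral curve of geometric genus $g$ in $|L|$ has at least $d_1d_2+1-g-g^c$ nodes.
\end{cor}

For the general member of a family we can be exact. We say that a curve in $|L|$ \emph{deforms to a nodal curve} if it lies in the closure of the Severi variety of integral nodal curves in $|L|$ with the same geometric genus.

\begin{thm}\label{four}
Let $(S,L)$ be a simple polarized abelian surface and let $g\geq 4$. Then the general member of every component of the locus of integral genus $g$ curves in $|L|$ is nodal.
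\end{thm}

For $g\geq5$ and $(S,L)$ general of type $(1,n)$, this is due to Knutsen, Lelli-Chiesa and Mongardi \cite[Thm.~1.3]{KLM}. In the one remaining genus, the conjecture of Dedieu and Sernesi can fail even on a general surface.

\begin{thm}\label{three}
Let $(S,L)$ be a general $(d_1,d_2)$-polarized abelian surface. The locus of integral genus $3$ curves in $|L|$ has a component whose general member is not nodal if and only if $2\mid d_1$ and $4\mid d_2$. The general member of such a component has bielliptic normalization, and its singularities are one ordinary $4$-tuple point and possibly nodes.
\end{thm}

Together with \cite[Thm.~1.1]{KL}, the last two theorems settle the problem on general abelian surfaces.

\begin{cor}\label{all}
Let $(S,L)$ be a general $(d_1,d_2)$-polarized abelian surface. Every integral genus $g$ curve in $|L|$ deforms to a nodal curve, with exactly the following exceptions: $g=2$ and $4\mid d_2$; or $g=3$, $2\mid d_1$ and $4\mid d_2$.
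\end{cor}

All our proofs are about triple points. They rely on the translations of $S$, and they give no information on Chen's conjecture. An argument with the Gauss map reduces Theorem \ref{bounded} to the following statement.

\begin{thm}\label{triples}
There is an absolute constant $c_0$ with the following property. Let $S$ be as in Theorem \ref{bounded}, and let $f:C\to S$ be a morphism from a smooth projective curve of genus $g$, birational onto its image. Then there are at most $g^{c_0}$ ordered triples of distinct points of $C$ having the same image.
\end{thm}

The reduction is carried out in Section \ref{prima}, where we also prove Theorems \ref{four} and \ref{three}. A triple point that persists in a maximal family defines a $g^1_3$ on the normalization. As in \cite{KLM}, we view this pencil as a rational curve of $0$-cycles on $S$, and Mumford's $2$-form \cite{Mu} then gives $g\leq4$. For $g=4$ these rational curves are the solutions of a second order differential equation. A theorem of Cartan turns them into the lines of a plane, and we obtain a triple plane that cannot exist. For $g=3$ we degenerate the curve, keeping the surface fixed, and apply \cite{KL} to the limit.

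Theorem \ref{triples} is proved in Section \ref{seconda}, by the differential algebraic method of Buium \cite{Bu} in the quantitative form of Hrushovski--Pillay \cite{HP} and Binyamini \cite{Bi}. Applied on the abelian variety, this method gives bounds that grow with the degree. We write the differential equations on $C\times C\times C$ instead, where their degrees turn out to depend only on $g$.

\section{Triple points and proof of the main theorems}\label{prima}
In this section we deduce Theorem \ref{bounded} from Theorem \ref{triples}, and we prove Theorems \ref{four} and \ref{three}.

\subsection{Curves on simple abelian surfaces}
Except in Example \ref{product}, $S$ denotes a simple abelian surface. We set $U:=H^0(S,\Omega^1_S)$ and fix a nonzero holomorphic $2$-form $\omega$ on $S$. If $\varphi:\Gamma\to S$ is a nonconstant morphism from a smooth projective curve, then $J(\Gamma)\to S$ is surjective. Hence $\varphi^*$ is injective on $U$, the genus of $\Gamma$ is at least $2$, and the Gauss map of $\varphi$ is not constant. We often regard $U$ as a subspace of $H^0(K_\Gamma)$.

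\subsection{Reduction of Theorem \ref{bounded} to Theorem \ref{triples}}
Assume that $S$ cannot be defined over $\Qbar$, and take $c_0\geq1$. Let $\varphi:\Gamma\to S$ be nonconstant, with $\Gamma$ of genus $\gamma$. It factors through the normalization of its image, by a map of degree at most $\gamma-1$. Theorem \ref{triples} therefore gives
\begin{equation}\label{fibre}
\#\varphi^{-1}(0)\leq(\gamma-1)(\gamma^{c_0}+2)\leq\gamma^{c_0+2}.
\end{equation}

Let $f:C\to\oC\subset S$ be the normalization. Choose a basis $dz,dw$ of $U$ such that $dz$ vanishes on no tangent line to a branch of $\oC$ at a singular point. The Gauss map $G:=dw/dz:C\to\PP^1$ has degree $k\leq 2g-2$. The divisor $C\times_{\PP^1}C$ in $C\times C$ is reduced, and we write it as $\Delta+\Gamma$, with $\Delta$ the diagonal. Let $\Gamma_i$ be the normalizations of the components of $\Gamma$, and $\gamma_i$ their genera. By adjunction,
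\begin{equation}\label{genera}
\sum_i(2\gamma_i-2)\leq 2k^2+2k(2g-2)\leq 16(g-1)^2.
\end{equation}
Define $\varphi_i:\Gamma_i\to S$ by $(p,q)\mapsto f(p)-f(q)$. It is not identically zero, because $f$ is birational onto its image. Hence, if $e\in\varphi_i^{-1}(0)$, then $\varphi_i$ is nonconstant and $n(e):=1+\ord_e\varphi_i^*dz$ is finite. By \eqref{fibre}, the sum $N$ of all the $n(e)$ satisfies
\begin{equation}\label{enne}
N\leq\sum_i\left(\gamma_i^{c_0+2}+2\gamma_i-2\right).
\end{equation}

\begin{lem}\label{local}
Let $y\in\oC$ be a singular point of multiplicity $m$, and let $N_y$ be the sum of the $n(e)$ for the points $e$ lying over $f^{-1}(y)\times f^{-1}(y)$. Then $2\delta_y\leq m(m-1)+N_y$.
\end{lem}
\begin{proof}
Center the coordinates $z,w$ at $y$. Let $w_1(z),\dots,w_m(z)$ be the Puiseux roots of $\oC$, and let $r$ be the number of branches. The order of the discriminant is
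$$
2\delta_y+m-r=\sum_{i\neq j}\ord_z(w_i-w_j)=m(m-1)+\sum_{i\neq j}\ord_z(w_i'-w_j').
$$
Near $f^{-1}(y)\times f^{-1}(y)$, write the curve $z(p)=z(q)$ as $\Delta+Z$. The sheets of $Z$ over the $z$-disc correspond to the pairs $i\neq j$, and on them $G(p)-G(q)=w_i'-w_j'$. The last sum is thus the local intersection number $Z\cdot(\Delta+\Gamma)$. Finally, $Z\cdot\Delta=m-r$ and $Z\cdot\Gamma\leq(\Delta+Z)\cdot\Gamma=N_y$.
\end{proof}

The sum of $m(m-1)$ over the points with $m\geq3$ is at most $g^{c_0}$, by Theorem \ref{triples}. By Lemma \ref{local}, a double point other than a node either has $N_y>0$ or is an ordinary cusp. There are at most $2g-2$ cusps, since $f^*dz$ vanishes at them. Summing over the singular points other than nodes, we get
$$
\sum 2\delta_y\leq g^{c_0}+2(2g-2)+3N.
$$
Theorem \ref{bounded} now follows from \eqref{genera} and \eqref{enne}.

\begin{proof}[Proof of Corollary \ref{finite}]
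The pairs $(S,L)$ violating the conclusion form a constructible subset of the moduli space. Write it as a finite union of irreducible locally closed sets, and suppose that one of them has positive dimension and contains a simple surface. In this set, the surfaces that are nonsimple or defined over $\Qbar$ lie in a countable union of proper closed subsets. Any other point contradicts Theorem \ref{bounded}.
\end{proof}

\begin{ex}\label{product}
Let $E_2$ be an elliptic curve with a group automorphism $\zeta$ of order $3$, and let $E_2\to\PP^1$ be the quotient. Let $E_1$ be any elliptic curve, with a general double cover $E_1\to\PP^1$. The curve $C:=E_1\times_{\PP^1}E_2$ is smooth of genus $7$, and it is stable under no nonzero translation of the form $(0,t)$. Hence $(a,e)\mapsto(a,ne)$ maps $C$ birationally onto a curve in $E_1\times E_2$. This map identifies $(a,e)$, $(a,\zeta e)$ and $(a,\zeta^2e)$ whenever $ne=0$. The number of points of multiplicity at least $3$ therefore tends to infinity with $n$.
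\end{ex}

\subsection{Equigeneric families and Theorem \ref{four} for $g\geq5$}\label{families}
Let $g\geq 3$, and let $V$ be a component of the locus of integral genus $g$ curves algebraically equivalent to $L$. These components are obtained from those in $|L|$ by translation. Let $f:C\to S$ be the normalization of a general member. We recall some standard facts (cf.~\cite{DS}). Preserving the total $\delta$-invariant imposes at most $\delta$ conditions, so $\dim V\geq g$. By \cite[p.~26]{AC}, the tangent space to $V$ injects in $H^0(K_C-R)$, where $R$ is the ramification divisor of $f$. Hence $f$ is an immersion, $\dim V=g$, and $\omega$ identifies the tangent space with $H^0(N_f)=H^0(K_C)$. The translations correspond to $U\subset H^0(K_C)$.

The curve $C$ is not hyperelliptic (cf.~\cite{Pi}). Otherwise, after a translation, it would map to a rational curve on the Kummer surface of $S$. There are only countably many of those, and we would get $\dim V=2$.

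Replace $V$ by an \'etale cover of an open subset, over which the family has a simultaneous normalization, and the singular points and their preimages form sections. Let $y$ be a singular point. Along $f^{-1}(y)$, any $\sigma\in H^0(K_C)$ agrees with the translation given by the velocity of $y$. Thus
\begin{equation}\label{span}
H^0(K_C)=U+H^0(K_C-f^{-1}(y)).
\end{equation}
If two branches at $y$ were tangent, their preimages would impose only one condition on $U$, hence on $|K_C|$, and $C$ would be hyperelliptic. So $y$ is an ordinary multiple point.

\emph{From now on we assume that $y$ is not a node.} Let $D=p_1+p_2+p_3$ consist of three of its preimages. By \eqref{span},
\begin{equation}\label{split}
H^0(K_C)=U\oplus H^0(K_C-D).
\end{equation}
Hence $|D|$ is a $g^1_3$, and it is base point free because $C$ is not hyperelliptic. We take $y$ as the origin of $S$, and let $V_0\subset V$ be the component through our curve of the locus where this singular point stays at $0$. Its tangent space is $H^0(K_C-D)$. After shrinking $V_0$, we have a family of smooth curves $\cC\to V_0$ with morphisms
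$$
F:\cC\to S,\qquad \pi:\cC\to\cR:=V_0\times\PP^1.
$$
Here $\pi$ is a triple cover, and $\pi^{-1}(V_0\times\infty)$ consists of the three sections $p_j$, which $F$ maps to $0$. The images of the fibers of $\pi$ define a morphism $\psi:\cR\to\mathrm{Sym}^3S$. Near a general point of $\cR$, we write $f_1,f_2,f_3$ for the three branches of $F\circ\pi^{-1}$.

\begin{lem}\label{mumford}
One has
\begin{equation}\label{sums}
f_1+f_2+f_3=0,\qquad f_1^*\omega+f_2^*\omega+f_3^*\omega=0.
\end{equation}
The closure $P$ of $\psi(\cR)$ is a surface, and near a general point the $f_j$ descend to local isomorphisms from $P$ to $S$. Moreover $g\leq4$, and $K_C\sim2D$ if $g=4$.
\end{lem}
\begin{proof}
The sum of the $f_j$ is constant on each $\PP^1$ and vanishes at $\infty$. The trace of $F^*\omega$ under $\pi$ is a holomorphic $2$-form on $V_0\times\PP^1$, so it is a pull-back from $V_0$, and its restriction to $V_0\times\infty$ is zero. This proves \eqref{sums}.

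The sum of the three pull-backs of $\omega$ is a symplectic form on the fourfold $\{s_1+s_2+s_3=0\}\subset S^3$. By \eqref{sums}, the map $(f_1,f_2,f_3)$ therefore has rank at most $2$. Each $f_j$ has rank $2$, since a nonzero element of $H^0(K_C-D)$ does not vanish at a general point. Hence the $df_j$ have the same kernel, which gives the assertions on $P$.

If $\sigma\in H^0(K_C-D)$ vanishes at one point of a general fiber of $C\to\PP^1$, it lifts to a vector in this common kernel. It then vanishes on the whole fiber. So the map $C\to\PP^{g-3}$ defined by $|K_C-D|$ factors through the triple cover, and $2g-5\geq3(g-3)$. This means $g\leq4$, and for $g=4$ it forces $K_C-D\sim D$.
\end{proof}

This proves Theorem \ref{four} for $g\geq5$.

\subsection{Theorem \ref{four} for $g=4$}
We keep the above notation, with $g=4$, and derive a contradiction. Let $x$ be the affine coordinate on $\PP^1$, and let $\sigma_0$ be a differential on $C$ with divisor $2D$. Then $H^0(K_C-D)=\langle\sigma_0,x\sigma_0\rangle$. By \eqref{split}, the space $W:=\langle\sigma_0,x\sigma_0,x^2\sigma_0\rangle$ meets $U$ in a line. For $b\in V_0$, let $\eta_b$ be a generator of this line, and put $R_b:=\psi(b\times\PP^1)\subset P$.

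Let $\xi:=d\psi(\partial/\partial x)$ be the tangent vector to $R_b$. The differential $(x-x_0)\sigma_0$ has simple zeros over a general point $x_0$. Therefore the direction of $R_b$ varies to first order as $b$ moves among the curves through a general point of $P$. In other words,
\begin{equation}\label{etale}
[\xi]:\cR\dashrightarrow\PP(T_P)\quad\text{is generically \'etale.}
\end{equation}

\begin{lem}\label{mobius}
Near a general point of $P$ there is an isomorphism $\theta:U\otimes\mathcal O_P\to\Omega^1_P$ such that $\theta(\eta_b)$ restricts to zero on $R_b$.
\end{lem}
\begin{proof}
Write $f_j^*\omega=\lambda_jf_1^*\omega$ on $P$, so that $1+\lambda_2+\lambda_3=0$. Let $\sigma\in T_bV_0$, and let $\nu$ be its image under $d\psi$. As a differential on $C$, $\sigma$ takes the values $f_j^*\omega(\nu,\xi)$ on the three lifts of $\partial/\partial x$. These values are in the ratio $1:\lambda_2:\lambda_3$. The same then holds for every element of $W$, in particular for $\eta_b$. Hence
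$$
\theta(\eta):=f_2^*\eta-\lambda_2f_1^*\eta
$$
satisfies $\theta(\eta_b)(\xi)=0$.

Suppose that $\theta$ has rank at most $1$ everywhere. Since $[\xi]$ varies by \eqref{etale}, the covector $\theta(\eta_b)$ must be zero at the points of $R_b$. If the generic rank is $1$, the kernel of $\theta$ is then constant along every $R_b$, so it is constant, again by \eqref{etale}. In either case there is a fixed $\eta\neq0$ with $\theta(\eta)=0$. By \eqref{sums}, this gives
$$
f_j^*\eta=\lambda_jf_1^*\eta\qquad(j=2,3).
$$
Let $Y$ be a smooth projective model of the algebraic surface in $S^3$ parametrized by $(f_1,f_2,f_3)$. The $\lambda_j$ are rational functions on $Y$, and $d\lambda_j\wedge f_1^*\eta=0$. If $\lambda_j$ were not constant, $f_1$ would map its general level curve to a curve on which $\eta$ vanishes. This is impossible since $S$ is simple. So $\lambda_j$ is a nonzero constant.

The simple Hodge structures $f_1^*H^1(S,\QQ)$ and $f_j^*H^1(S,\QQ)$ then have nonzero intersection in $H^1(Y,\QQ)$, so they coincide. Thus $f_j^*=f_1^*\circ\alpha$ for an automorphism $\alpha$ of the Hodge structure $H^1(S,\QQ)$. On $U$, this automorphism has determinant $\lambda_j$ and an eigenvalue $\lambda_j$. Its other eigenvalue is $1$, and simplicity gives $\alpha=1$. Hence $\lambda_2=\lambda_3=1$, contradicting $1+\lambda_2+\lambda_3=0$.
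\end{proof}

The solutions of a holomorphic equation $t''=H(s,t,t')$ form, locally, a surface. The solutions through a given point form a curve in that surface, and these curves are the solutions of the \emph{dual} equation. We use the following theorem of Cartan (\cite{Ca}; see also \cite[\S6]{Ar}): \emph{if the right hand sides of both an equation and its dual are polynomials of degree at most $3$ in the first derivative, then each of them becomes $t''=0$ in suitable local coordinates.} The link between such equations and families of rational curves is Hitchin's \cite{Hi}.

\begin{lem}\label{plane}
There are a smooth projective surface $T$ and generically finite morphisms $\rho:T\to\PP^2$ and $\varphi:T\to S$, with $\deg\rho=3$, having the following properties. The preimage $C$ of a general line has genus $4$, and the divisor of $\varphi^*\omega$ cuts on $C$ three distinct points with the same image under $\rho$.
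\end{lem}
\begin{proof}
By \eqref{etale}, the curves $R_b$ are locally the solutions of a second order equation on $P$. By Lemma \ref{mobius}, this equation has a first integral which is an invertible fractional linear function of the slope. Differentiating the first integral shows that the right hand side has degree at most $3$ in the slope.

The solutions of the dual equation are the images in $V_0$ of the fibers of $\psi$. We identify $\cR$ with $\PP(T_{V_0})$, by sending $(b,x)$ to the line of sections of $K_C-D\sim D$ vanishing on the fiber over $x$. The system $|K_C-D|$ is base point free, so $f^{-1}(0)=D$ by \eqref{span}. Thus $F$ lifts to a morphism $\widetilde F$ to the blow-up of $S$ at $0$. On each curve of the family, $\widetilde F$ is an immersion with normal bundle $K_C-D$, and this bundle is generated by $T_bV_0$. Hence $\widetilde F$ is a submersion, and at every point $q\in\cC$ the line $\ker d\widetilde F$ projects isomorphically to the line $\pi(q)\subset T_bV_0$.

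Take coordinates $(s,t)$ on $V_0$, and let $r=dt/ds$ be the slope on $\cR$. Over $r\neq\infty$, the line field $\ker d\widetilde F$ has a generator with image $\partial_s+r\partial_t+H\partial_r$, where $H$ is holomorphic on this part of $\cC$. By Lemma \ref{mumford}, $H$ is constant on the general fiber of $\pi$, so it descends to a holomorphic function on $\cR\setminus\{r=\infty\}$. Exchanging $s$ and $t$ shows that $H/r^3$ is bounded near $r=\infty$. So $H$, which is the right hand side of the dual equation, is a polynomial of degree at most $3$ in $r$.

By Cartan's theorem, some open set $B\subset V_0$ can be identified with a ball in the dual plane, in such a way that the solutions are the lines. Then $\cR|_B=\{(\ell,a):\ell\in B,\ a\in\ell\}$, and $\psi$ factors through the projection onto the open set $\bigcup_{\ell\in B}\ell\subset\PP^2$. Every meromorphic function on a connected neighborhood of a line in $\PP^2$ is rational \cite{HM}. So $\psi$ is induced by a rational map $\psi':\PP^2\dashrightarrow P$.

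Let $T$ be a desingularization of the closure in $\PP^2\times S$ of the set of pairs $(a,s)$ with $a$ general and $s\in\psi'(a)$. Let $\rho$ and $\varphi$ be the projections. The preimage of a general $\ell\in B$ is smooth, and it is birational to the corresponding curve $C$ of our family. So it is isomorphic to $C$, and $T$ is irreducible. The restriction to $C$ of $\mathrm{div}(\varphi^*\omega)$ is the zero divisor of $N_{C/T}\to N_f=K_C$. Now $N_{C/T}$ is generated by the sections obtained by moving $\ell$, and their images form $H^0(K_C-D)$. The zero divisor is therefore $D$.
\end{proof}

We now show that $T$ cannot exist. We have $C^2=3$ and $K_T\cdot C=3$, and $E:=\mathrm{div}(\varphi^*\omega)$ is an effective canonical divisor. Suppose that $T$ is of general type. By the Hodge index theorem, its minimal model has $K^2\leq3$. But a minimal irregular surface of general type satisfies $K^2\geq2p_g$ \cite[Thm.~6.1]{De}, and here $p_g\geq q\geq2$, a contradiction. The surface $T$ is not covered by elliptic curves either, since $S$ is simple. So $T$ is birational to an abelian surface $S'$ isogenous to $S$, and $E$ is the relative canonical divisor of $T\to S'$.

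Let $E_1,\dots,E_k$ be the components of $E$ that meet $C$, so that $k\leq3$. They have multiplicity one in $E$, hence they arise by blowing up $k$ distinct points of $S'$. The other components are contracted by $\rho$. We may therefore assume that $T$ is the blow-up of $S'$ at these points. The curve $\rho(E)$ meets a general line in a single point, so it is a line. Its pull-back is $E+Z$, with $Z$ effective and
$$
Z\sim C-K_T,\qquad C\cdot Z=0,\qquad K_T\cdot Z=3+k\leq6.
$$
In particular $Z\neq0$. A component $\Gamma$ of $Z$ satisfies $C\cdot\Gamma=0$, so $\Gamma^2<0$ and $\Gamma$ is none of the $E_i$. Since $S'$ is simple, $K_T\cdot\Gamma+\Gamma^2\geq2$, and thus $K_T\cdot\Gamma\geq3$. If $\Gamma$ had multiplicity one in $Z$, we would get
$$
0=C\cdot\Gamma=K_T\cdot\Gamma+Z\cdot\Gamma\geq K_T\cdot\Gamma+\Gamma^2\geq2.
$$
The only possibility left is $Z=2\Gamma$ with $K_T\cdot\Gamma=3$. Then $0=C\cdot\Gamma=3+2\Gamma^2$, which is absurd. This completes the proof of Theorem \ref{four}.

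\subsection{Proof of Theorem \ref{three}}
The conditions in the statement are constructible, so we may assume that $S$ is very general. Then $S$ is simple, and any smooth genus $2$ curve $X$ with Jacobian isogenous to $S$ is very general. By \cite[Thm.~1.4]{KL}, such a curve has the following property:
\begin{itemize}
\item[(*)] three distinct points of $X$ whose differences are torsion in $J(X)$ are Weierstrass points.
\end{itemize}
We need a complement concerning pairs of points.

\begin{lem}\label{pairs}
Let $a\neq b$ be points of a very general genus $2$ curve $X$, with $a-b$ torsion. Then $a+b\not\sim K_X$. If $a+b+s\sim w_1+w_2+w_3$ for a point $s$ and Weierstrass points $w_i$, then $a$ and $b$ are Weierstrass points.
\end{lem}
\begin{proof}
Let $w$ be a Weierstrass point. If $a+b\sim K_X$, then neither $a$ nor $b$ is a Weierstrass point, while $2(a-w)\sim a-b$. The points $a,b,w$ then contradict (*).

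For the second assertion put $J:=J(X)$, $\Theta:=X-w$, $t:=a-b$ and $\alpha:=a-w$. The hypothesis gives
\begin{equation}\label{theta}
\alpha\in\Theta\cap(\Theta+t),\qquad 2\alpha-t\in\Theta+J[2].
\end{equation}
The existence of such an $\alpha$ does not depend on the choice of the symmetric theta divisor. It is a closed condition on the moduli space of principally polarized abelian surfaces with a point $t$ of given order $n$. This space is irreducible and finite over $\mathcal A_2$, so the condition holds at all of its points. Take a product of elliptic curves, with $\Theta$ the union of the two factors, and $t=(t_1,t_2)$ with both $t_i$ of order $n$. Then $\alpha$ is $(t_1,0)$ or $(0,t_2)$, and $2\alpha-t=\pm(t_1,-t_2)$. So \eqref{theta} forces $n=2$. Hence $2a\sim2b$, and $a,b$ are Weierstrass points.
\end{proof}

We return to the situation of \S\ref{families} with $g=3$, so that $V_0$ is a curve. The connected component $E$ of the kernel of $J(C)\to S$ is an elliptic curve, with homology
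$$\Lambda:=\ker\big(f_*:H_1(C,\ZZ)\to H_1(S,\ZZ)\big).$$
The intersection form on $\Lambda$ is $n$ times a unimodular form, where $n\geq 2$ is the degree of the cover $C\to E$ dual to the inclusion $E\subset J(C)$.

\begin{prop}\label{bielliptic}
One has $n=2$, and $p_1,p_2,p_3$ are ramification points of $C\to E$.
\end{prop}
\begin{proof}
After a base change, complete $\cC\to V_0$ to a family of stable curves $\cC\to B$ over a smooth projective curve. The map $F$ extends, since $\cC$ has only rational double points. Suppose that all fibers are of compact type. Then $E$ has good reduction everywhere, so its $j$-invariant is constant, and all the Jacobians are isogenous. This leaves only countably many pairs $(C,f)$ up to translation, contradicting $\dim V=3$. So some fiber $C_0$ is not of compact type.

As $F$ does not contract $C_0$, one of its components has a normalization $X$ of genus $2$, and $J(X)$ is isogenous to $S$. By stability, $C_0$ is either the union of $X$ and a nodal rational tail, or it is obtained from $X$ by gluing two points $a\neq b$. In the first case the tail is contracted and $\Lambda$ is unimodular, which is impossible. So we are in the second case, and $a-b$ is torsion because $F(a)=F(b)$.

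The vanishing cycle $\delta$ is a primitive element of $\Lambda$. Hence $n$ is the least positive value of $\gamma\cdot\delta$ for $\gamma\in\Lambda$. A class $\gamma\in H_1(C,\ZZ)$ specializes to a chain on $X$ with boundary $\pm(\gamma\cdot\delta)(a-b)$, and it lies in $\Lambda$ if and only if all forms in $U=H^0(K_X)$ have zero integral on this chain. By Abel's theorem, $n$ is the order of $a-b$.

The map $X\to S$ is an immersion, and its Gauss map is the hyperelliptic cover. By Lemma \ref{pairs}, its branches at $a$ and $b$ are transversal. So $\cC\to S\times B$ is unramified, and hence locally injective, along $C_0$. Since $F(p_j)=0$, the limits $p_j(0)\in C_0$ are therefore distinct.

If one of these limits is the node, then $a$, $b$ and the other two limits are Weierstrass points by (*). If none is, then all three are Weierstrass points by (*). In that case $h^0(C_0,\mathcal O(\sum p_j(0)))\geq2$ by semicontinuity, so a nonzero section vanishes at the node, and Lemma \ref{pairs} applies. In both cases $a$ and $b$ are Weierstrass points, and $n=2$.

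The involution $\iota$ of $C\to E$ acts as $-1$ on $U$. Hence the images under $f$ of its four fixed points differ by $2$-torsion points. It extends to the stable family, and on $X$ it induces the hyperelliptic involution. At least two of the limits, say $p_1(0)$ and $p_2(0)$, are smooth points of $C_0$. They are fixed by $\iota$, so they lie on local sections $q_1,q_2$ of fixed points. The $2$-torsion point $F(q_1)-F(q_2)$ is zero on $C_0$, so it is identically zero. The branches of $X\to S$ at two distinct Weierstrass points are transversal, and therefore the nearby branches meet exactly once. It follows that $p_1=q_1$ and $p_2=q_2$.

As $C$ is not hyperelliptic, the only canonical divisor containing $p_1+p_2$ is the ramification divisor of $C\to E$. Since $h^0(K_C-D)=1$, it also contains $p_3$.
\end{proof}

We use the following facts from \cite[\S1]{Ba}. The curve $C$ embeds in $A:=J(C)/E$, where it defines a polarization $M$ of type $(1,2)$, and the four ramification points are the base points of the pencil $|M|$. On any simple $(1,2)$-polarized surface $(A,M)$, the general member of $|M|$ is smooth of genus $3$, and the base points form an orbit of the kernel $K(M)\simeq\ZZ_2^{\oplus2}$ of the polarization. We also recall that a polarization of type $(d_1,d_2)$ has class $d_1\,u_1\wedge v_1+d_2\,u_2\wedge v_2$ in $H_2=\bigwedge^2H_1$, for a suitable basis of the lattice. In such a basis for $M$, the group $K(M)$ is generated by $u_1/2$ and $v_1/2$.

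Up to translation, $f$ is the restriction of an isogeny $A\to S$. By Proposition \ref{bielliptic}, this isogeny identifies three base points. It therefore kills $K(M)$ and identifies all four. The proposition applies to any three branches at any singular point. So the general member of $V$ has one ordinary $4$-tuple point, and its other singularities are nodes. On $A/K(M)$ the class of $C$ becomes
$$
4\,\frac{u_1}{2}\wedge\frac{v_1}{2}+2\,u_2\wedge v_2,
$$
which is divisible by $2$ and has self-intersection $16$. Pushing it forward to $S$ gives $2\mid d_1$ and $16\mid 2d_1d_2$. As $d_1\mid d_2$, it follows that $4\mid d_2$. The next example gives the converse and completes the proof of Theorem \ref{three}.

\begin{ex}\label{quadruple}
Assume that $2\mid d_1$ and $4\mid d_2$, and choose a basis as above for $(S,L)$. Let $\lambda:A\to S$ be the isogeny defined by the sublattice
$$
\Big\langle \tfrac{d_1}{2}u_1,\ v_1,\ \tfrac{d_2}{2}u_2,\ 2v_2\Big\rangle.
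$$
The class of $L$ is the push-forward of a polarization $M$ of type $(1,2)$. The group $K(M)$ is generated by $\frac{d_2}{4}u_2$ and $v_2$, so it lies in $\ker\lambda$.

The general member of $|M|$ maps birationally onto its image. Otherwise, all members would be invariant under a fixed translation of prime order. They would descend to a pencil of self-intersection at most $2$ on a simple abelian surface, and no such pencil exists. After a translation, the images thus form a one-dimensional family of genus $3$ curves in $|L|$, which is dense in a component. Each of them has a point of multiplicity at least $4$, at the image of the base points.
\end{ex}

\section{Proof of Theorem \ref{triples}}\label{seconda}
The finite group $H$ of translations preserving $f(C)$ acts freely on $C$, so $|H|\leq g-1$. The map $C/H\to S/H$ again satisfies the hypotheses of the theorem. Distinct points of a fiber of $f$ remain distinct in $C/H$, and a triple for $C/H$ comes from at most $|H|$ triples for $C$. We may therefore assume that \emph{no nonzero translation preserves $f(C)$}.

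The triples to be counted lie in the fiber over $0$ of
$$
\Phi:C^3\to S^2,\qquad(p_1,p_2,p_3)\mapsto\big(f(p_2)-f(p_1),\,f(p_3)-f(p_1)\big).
$$
The next lemma holds over any algebraically closed field of characteristic zero. Baker and Poonen \cite{BP} use a difference map in a similar way to study torsion packets.

\begin{lem}\label{nocoset}
Let $Y\subset C^3$ be an irreducible closed subvariety of positive dimension, contained in no diagonal $p_i=p_j$. Then $\Phi(Y)$ is not a translate of an abelian subvariety.
\end{lem}
\begin{proof}
Suppose that it is a translate of $A\subset S^2$. As $S$ is simple, $\dim A$ is $0$ or $2$, and some nonzero homomorphism $(a_2,a_3):S^2\to S$ kills $A$. If $A=0$ we choose $(a_2,a_3)=(1,0)$. Put $a_1:=-a_2-a_3$. Then $\sum a_if(p_i)$ is constant on $Y$, and each $a_i$ is zero or an isogeny.

Assume that one of the $a_i$ vanishes. For the other two indices, $f(p_j)-f(p_k)$ is then constant on $Y$. If $p_j$ varies, this constant preserves $f(C)$, so it is zero and $Y$ lies in a diagonal. If $p_j$ is constant, so is $p_k$, and $\Phi(Y)$ is a curve. Both cases are excluded.

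So all the $a_i$ are isogenies, and $\dim Y\geq\dim A=2$. At a general point of $Y$, the differential of $\sum a_if(p_i):C^3\to S$ then has rank at most $1$. On the other hand, $Y$ dominates the product of two of the factors. The Gauss map of $f$ is not constant, so the rank is $2$, a contradiction.
\end{proof}

We now pass to a differential field. Let $k\subset\mathbb C$ be a countable algebraically closed field over which $S$, $C$ and $f$ are defined. The moduli point of $S$, with some polarization, has a transcendental coordinate. Choose a derivation $\partial$ of $k$ that does not kill this coordinate, and embed $(k,\partial)$ in a differentially closed field $\KK$ with field of constants $\KK_0$. From now on we work over $\KK$. The surface $S$ is still simple, and it is not isogenous to one defined over $\KK_0$. We use three known results.

\begin{itemize}
\item[(i)] \emph{Manin's homomorphism} \cite{Ma}. Let $\eta\in U$. Since $H^1_{dR}(S)$ has dimension $4$, there is an operator $\sum_{i=0}^4a_i\partial^i$, with $a_i\in\KK$ and $a_4=1$, which kills the class of $\eta$ under the Gauss--Manin connection. Applying it to $\int_0^s\eta$ defines a differential algebraic homomorphism $\mu_\eta:S(\KK)\to\KK$, with leading term $\partial^3(\eta(\partial s))$.

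On the curve $C$ it is computed as follows. Let $x\in\KK(C)$ be nonconstant, and let $\widetilde\partial$ be the derivation of $\KK(C)$ extending $\partial$ with $\widetilde\partial x=0$. Write $f^*\eta=u\,dx$. Then $\sum_ia_i(\widetilde\partial^iu)\,dx=dv$ for some $v\in\KK(C)$. Away from the poles of these functions one has $\mu_\eta(f(q)-f(p))=M_\eta(q)-M_\eta(p)$, where
\begin{equation}\label{manin}
M_\eta(p):=v(p)+\sum_{i=1}^4a_i\sum_{j=0}^{i-1}\partial^{\,i-1-j}\Big((\widetilde\partial^ju)(p)\cdot\partial(x(p))\Big).
\end{equation}

\item[(ii)] \emph{Buium's theorem} (\cite{Bu}; see also \cite{Hr}). Let $A$ be an abelian variety over $\KK$ with no nonzero isogeny factor defined over $\KK_0$. Let $\Sigma\subset A(\KK)$ be a Kolchin closed subgroup of finite absolute dimension. An irreducible closed subvariety of $A$ in which the points of $\Sigma$ are Zariski dense is a translate of an abelian subvariety.

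\item[(iii)] \emph{The differential B\'ezout theorem} (\cite[\S1.2]{Bi}, improving \cite{HP}). Suppose that a system of polynomial differential equations in $r$ unknowns, of order at most $l$ and degree at most $N$, has finitely many solutions in $\KK^r$. Then it has at most $c(r,l)\,N^{r(l+1)}$ solutions.
\end{itemize}

Fix a basis $\eta_1,\eta_2$ of $U$, and let $\Sigma\subset S(\KK)$ be the common kernel of $\mu_{\eta_1}$ and $\mu_{\eta_2}$. Its two equations express the fourth derivatives of local coordinates on $S$ in terms of the lower ones. So $\Sigma$ has finite absolute dimension, and (ii) applies to $\Sigma^2\subset S^2(\KK)$. The point of the proof is that the degree of \eqref{manin} can be bounded without reference to $f$.

Let $\mathcal F\subset C$ be the finite set of points lying over singular points of $f(C)$. Embed $C$ by a line bundle of degree $2g+1$, and project it generically to a nodal plane curve $Q(x,y)=0$, with general affine coordinates. Then the line at infinity is transversal to the curve, and $x$ has a simple pole at each point at infinity and only simple ramification. Moreover, $x$ is injective on $\mathcal F$, and $\mathcal F$ lies in the part $C^\circ$ of the affine curve where $Q_y:=\partial Q/\partial y$ is nonzero.

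\begin{lem}\label{degree}
On $C^\circ$ one has $M_\eta=R/Q_y^{13}$, where $R$ is a differential polynomial in $x,y$ of order at most $4$ and of degree at most an absolute constant times $g$.
\end{lem}
\begin{proof}
The function $u=f^*\eta/dx$ has at most simple poles at the ramification points of $x$. It is regular elsewhere, and it vanishes to order at least $2$ at infinity. The derivation $\widetilde\partial$ preserves $\KK[x]$ and $\KK[1/x]$, and it kills $1/x$. Hence it preserves the local ring of every point where $x$ is unramified, as well as the powers of the maximal ideal at the points at infinity. At a ramification point it maps the local ring into the inverse different, so it raises the order of a pole by at most $2$.

Consequently, if $h$ is one of the functions $\widetilde\partial^ju$ with $j\leq4$, or the function $v$, then $h$ has poles only at the ramification points, and these have order at most $9$. The function $Q_y$ vanishes at these points, and it lies in the conductor of $\KK[x,y]/(Q)$. So $h\,Q_y^{10}$ belongs to $\KK[x,y]/(Q)$. Its poles at infinity have order at most $20g$. Since the top degree form of $Q$ is squarefree, it is represented by a polynomial of degree at most $20g$. The lemma follows by substituting in \eqref{manin}, where each term is differentiated at most three more times.
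\end{proof}

Let $Z$ be the set of triples $(p_1,p_2,p_3)$ of points of $C^\circ(\KK)$ with distinct $x$-coordinates such that
\begin{equation}\label{system}
M_{\eta_i}(p_1)=M_{\eta_i}(p_2)=M_{\eta_i}(p_3)\qquad(i=1,2).
\end{equation}
By (i), $Z$ contains every triple of distinct points with the same image under $f$, and $\Phi(Z)\subset\Sigma^2$. Suppose that $Z$ is infinite, and let $Y$ be a positive-dimensional component of its Zariski closure. Then $Y$ lies in no diagonal, and the points of $\Sigma^2$ are dense in $\Phi(Y)$. By (ii), this contradicts Lemma \ref{nocoset}. So $Z$ is finite.

Write $p_j=(x_j,y_j)$. With one auxiliary unknown $s$, the set $Z$ is defined by the equations $Q(x_j,y_j)=0$, the equation
$$
s\prod_jQ_y(x_j,y_j)\prod_{i<j}(x_i-x_j)=1,
$$
and the equations \eqref{system} with denominators cleared. By Lemma \ref{degree}, this is a system in $7$ unknowns of order at most $4$ and degree $O(g)$. By (iii), $|Z|=O(g^{35})$ with an absolute implied constant. Since $g\geq2$, this proves Theorem \ref{triples}. \qed

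\begin{rem}
The transcendence of $S$ is used only in order to apply (ii). If $S$ is defined over $\Qbar$, it is constant for every derivation. If $f$ is also defined over $\Qbar$, then every triple of constant points of $C^\circ$ solves \eqref{system}. A bound for these curves would thus need a different argument.
\end{rem}

\end{document}
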